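# Enriques manifolds of index seven and of O'Grady type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct Enriques manifolds of index 7. All previously known examples have index 2, 3 or 4. We determine all pairs (dimension, index) of Enriques manifolds whose universal cover is of generalized Kummer type. We also construct the first Enriques manifolds covered by hyperkähler manifolds of OG6 type, with both possible indices, 2 and 4.

## 1. Introduction

A *hyperkähler manifold* will mean a simply connected compact Kähler manifold $X$ with $H^{2,0}(X)$ spanned by a symplectic form $\sigma$. An *Enriques manifold* is a quotient of such an $X$ by a nontrivial free holomorphic group action. The group is cyclic, and its order $d$ is the *index*. Oguiso and Schröer [OS1] asked which indices occur.

The known deformation types of hyperkähler manifolds are $\mathrm{K3}^{[n]}$, $\mathrm{Kum}_n$, OG6 and OG10. The previous results, summarized in [FRTV, §1.1], are as follows.

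* Oguiso–Schröer [OS1] and Boissière–Nieper-Wißkirchen–Sarti [BNS] constructed examples of index 2 from type $\mathrm{K3}^{[n]}$, and of indices 2, 3 and 4 from type $\mathrm{Kum}_n$. No other index was known to occur.
* Pacienza and Sarti [PS] gave finite lists of candidate indices for these two types.
* Billi, F. Giovenzana, L. Giovenzana and Grossi [BGGG] proved that type OG10 gives no Enriques manifolds.
* Macrì and Mongardi have announced that type $\mathrm{K3}^{[n]}$ gives only index 2 (see [FRTV]).
* For type OG6, existence was open.

We settle the two remaining types.

**Theorem A.** *Let $n\ge2$. An Enriques manifold of index $d$ with universal cover of type $\mathrm{Kum}_n$ exists if and only if one of the following holds:*

1. *$d\in\{2,3,4\}$ and $d$ divides $n+1$;*
2. *$d=7$ and $n+1=7m$, where every prime factor of $m$ is congruent to $1$, $2$ or $4$ modulo $7$.*

*In case 2 every such Enriques manifold is rigid and has $b_2=1$.*

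Thus there are Enriques manifolds of index 7 in complex dimensions $12, 26, 54, 110, 152,\dots$. Existence in case 1 is the known result of [OS1, BNS].

**Theorem B.** *An Enriques manifold of index $d$ with universal cover of type OG6 exists if and only if $d\in\{2,4\}$.*

Granting the announced result of Macrì and Mongardi, the indices arising from all known deformation types are therefore exactly $2,3,4,7$. Our proofs do not use that result.

**Method.** Raman [Ra], following MacLachlan–Harvey and building on [OS2], studies an Enriques manifold as a fixed point of the deck group in the Teichmüller space of its cover. He combines the Torelli theorem with an analysis of lifts of symmetries. We run this idea backwards. We start with a monodromy operator of finite order, pass to a fixed point, and lift the operator to an automorphism.

The lift is ambiguous by automorphisms acting trivially on $H^2$, and the problem is to find a lift that acts freely. We attach to each lift an obstruction to having a fixed point. This obstruction is a *quadratic* function of the lift, and its polarization is computed by the commutator pairing of O'Grady's theta groups [OG]. If the polarization is nonzero, some lift has no fixed point. The quadratic dependence was suggested by the level-matching condition for asymmetric orbifolds [NSV].

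Non-symplectic automorphisms of order 7 in Kummer type already appear in the classification of Brandhorst and Cattaneo [BC]. What is new is that they can act freely.

## 2. Background

The *multiplier* of $f\in\operatorname{Aut}(X)$ is the scalar by which $f^*$ acts on $\sigma$. We give $H^2(X,\mathbb Z)$ the Beauville–Bogomolov form, and write $U$ for the hyperbolic plane. We use two general facts.

**(F1)** If a group of order $d$ acts freely on a hyperkähler manifold of dimension $2n$, then it is cyclic, the multiplier of a generator has order $d$, and $d\mid n+1$ [OS1, §2].

**(F2)** The period map is surjective on each component of the moduli space of marked hyperkähler manifolds. A hyperkähler manifold with an integral $(1,1)$-class of positive square is projective [Hu]. A Hodge isometry in the monodromy group $\operatorname{Mon}^2(X)$ that fixes a Kähler class is induced by an automorphism ([Ve], [M1, Theorem 1.3]).

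Put $N=n+1\ge3$. For an abelian surface $A$, let $K_n(A)$ be the fibre over $0$ of the sum map $A^{[N]}\to A$. For $X$ of type $\mathrm{Kum}_n$, that is, deformation equivalent to $K_n(A)$, we use the following.

**(K1)** $H^2(X,\mathbb Z)\cong U^3\oplus\langle-2N\rangle$. This is the orthogonal complement of any primitive $v\in U^4$ with $v^2=2N$.

**(K2)** $\operatorname{Mon}^2(X)$ consists of the isometries $g$ that preserve the orientation of positive 3-planes and act on the discriminant group by the scalar $\det g$ [M2, Mo].

**(K3)** The group $\operatorname{Aut}_0(X)$ of automorphisms acting trivially on $H^2$ is $\Gamma\rtimes\langle\iota\rangle$, where $\Gamma\cong(\mathbb Z/N)^4$ and the involution $\iota$ acts on $\Gamma$ by $-1$. This group and its action deform with $X$. On $K_n(A)$, the group $\Gamma=A[N]$ acts by translations ([BNS], [HT, Theorem 2.1]).

The subgroup $\Gamma$ is generated by the elements of order greater than 2 in $\operatorname{Aut}_0(X)$. Hence $\Gamma$ and its Sylow subgroups $\Gamma_p$ are normal in $\operatorname{Aut}(X)$.

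## 3. A quadratic obstruction to fixed points

Let a finite group $G$ act holomorphically on a simply connected compact Kähler manifold $X$. Fix an invariant Kähler metric, and put
$$\Lambda=H^2(X,\mathbb Z),\qquad \mathbb T=\operatorname{Hom}(\Lambda,U(1)).$$
Each $\lambda\in\Lambda$ is a character of $\mathbb T$, and $G$ acts on $\mathbb T$ by $\lambda(g\cdot t)=(g^*\lambda)(t)$.

For each element of a basis of $\Lambda$, choose a circle bundle with that Chern class and a connection with harmonic curvature. Their fibre product is a principal $\mathbb T$-bundle $P\to X$ with connection. The circle bundle associated with any $\lambda$ has Chern class $\lambda$ and harmonic curvature.

Let $\widetilde G$ be the group of pairs $(g,\tilde g)$, where $g\in G$ and $\tilde g:P\to P$ covers $g$, preserves the horizontal distribution, and satisfies $\tilde g(tp)=(g\cdot t)\tilde g(p)$. On a simply connected manifold, two torus bundles with connection that have the same curvature are isomorphic, uniquely up to a constant. Since $G$ preserves harmonic forms, we obtain an exact sequence
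$$1\to\mathbb T\to\widetilde G\to G\to1.$$

Let $\Gamma\subset G$ be an abelian normal subgroup acting trivially on $\Lambda$. We write it additively. Its preimage in $\widetilde G$ is a central extension of $\Gamma$ by $\mathbb T$. For $x,y\in\Gamma$ define
$$c_\lambda(x,y)=\lambda(\tilde x\tilde y\tilde x^{-1}\tilde y^{-1})\in U(1).$$

**Lemma 3.1.**

1. *The pairing $c_\lambda$ is bimultiplicative and alternating, and $c_{\lambda+\mu}=c_\lambda c_\mu$. For $g\in G$ we have $c_\lambda(gxg^{-1},gyg^{-1})=c_{g^*\lambda}(x,y)$.*
2. *It is independent of the metric, and is constant in families with a fibrewise $\Gamma$-action.*
3. *If $\lambda=c_1(L)$ for a holomorphic line bundle $L$, then $c_\lambda(x,y)$ is the commutator of any holomorphic lifts of $x$ and $y$ to $L$.*

*Proof.* Part 1 follows from the definition.

For part 2, choose a point $p$, a path $a$ from $p$ to $xp$, and a path $b$ from $p$ to $yp$. Up to orientation, $c_\lambda(x,y)$ is the holonomy around the loop $a\cdot xb\cdot(ya)^{-1}\cdot b^{-1}$. It therefore varies continuously with the data. It is a $|\Gamma|$-th root of unity, so it is locally constant. Finally, the space of $\Gamma$-invariant Kähler metrics is convex.

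For part 3, $L$ has a Hermitian metric with harmonic curvature, unique up to a constant. After rescaling by constants, holomorphic lifts preserve this metric and its Chern connection. ∎

We will compute $c_\lambda$ by pulling back to abelian varieties. There we use Mumford's formula [Mu, §24]: if a line bundle with Chern class $E$ is preserved by two translations $x,y$, then the commutator of their lifts is
$$\exp(\pm2\pi iE(x,y)).\tag{3.1}$$
Here $x,y$ are lifted to the universal cover, and the sign is a fixed convention.

Now let $f\in G$ and $\lambda\in\Lambda$ satisfy
$$f^d=1,\qquad \sum_{i=0}^{d-1}(f^*)^i\lambda=0.\tag{3.2}$$
Any lift $\tilde f$ has $\tilde f^{\,d}\in\mathbb T$. Set
$$o_{\lambda,d}(f)=\lambda(\tilde f^{\,d}).$$

**Lemma 3.2.** *The number $o_{\lambda,d}(f)$ is independent of the lift. It equals $1$ if $f$ has a fixed point.*

*Proof.* We have $(t\tilde f)^d=\big(\prod_i f^i\cdot t\big)\tilde f^{\,d}$, and $\lambda$ is trivial on the first factor by (3.2). If $f$ fixes a point, choose $\tilde f$ to fix a point of $P$ above it. Then $\tilde f^{\,d}\in\mathbb T$ has a fixed point on $P$, so it is trivial. ∎

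**Proposition 3.3.** *Assume (3.2). Let $\rho$ be conjugation by $f$ on $\Gamma$, and assume $\sum_{i=0}^{d-1}\rho^i=0$. Then $(zf)^d=1$ for all $z\in\Gamma$. Writing $o=o_{\lambda,d}$, we have*
$$\frac{o((x+y)f)\,o(f)}{o(xf)\,o(yf)}=\prod_{0\le i<j<d}c_\lambda(\rho^ix,\rho^jy).\tag{3.3}$$
*If the right side is different from $1$ for some $x,y$, then $o(zf)\ne1$ for some $z\in\Gamma$.*

*Proof.* Put $\tilde x_i=\tilde f^{\,i}\tilde x\tilde f^{-i}$, which lifts $\rho^ix$. Then
$$(\tilde x\tilde f)^d=\tilde x_0\tilde x_1\cdots\tilde x_{d-1}\,\tilde f^{\,d}.$$
The product $\prod\tilde x_i$ lies in $\mathbb T$ by hypothesis. Hence $(xf)^d=1$ and $o(xf)/o(f)=\lambda(\prod\tilde x_i)$.

Use $\tilde y\tilde x$ as the lift of $x+y$. Moving each $\tilde x_i$ past the $\tilde y_j$ with $j>i$ gives
$$\prod_i(\tilde y_i\tilde x_i)=\prod_{i<j}[\tilde x_i,\tilde y_j]\cdot\prod_i\tilde y_i\cdot\prod_i\tilde x_i.$$
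Applying $\lambda$ gives (3.3). ∎

## 4. Index seven

The number $-7$ is a square modulo every power of 2 and modulo 7, but not modulo 49. For any other prime $p$, it is a square modulo the powers of $p$ exactly when $p\equiv1,2,4\pmod 7$. So the condition on $N=n+1$ in Theorem A(2) is equivalent to
$$7\mid N\quad\text{and}\quad 4NC-B^2=7\ \text{ for some }B,C\in\mathbb Z.\tag{4.1}$$
In this section we assume (4.1) and write $N=7m$, so that $7\nmid m$.

### 4.1. An automorphism of order seven

Let $S=\{x\in\mathbb Z^7:\sum x_i=0\}$, and let $g$ be the cyclic shift. Using the standard dot product, define
$$(x,y)=(gx+g^{-1}x)\cdot y.$$
This form is even and $g$-invariant. Its signature is $(2,4)$, because $\cos(2\pi k/7)$ is positive for $k=1$ and negative for $k=2,3$.

As a module, $S\cong\mathbb Z[\zeta]$ with $\zeta=e^{2\pi i/7}$, and $\zeta+\zeta^{-1}$ is a unit. So the dual lattice $S^\vee$ is the same as for the dot product. The group $S^\vee/S\cong\mathbb Z/7$ is generated by
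$$\omega=(1,0,\dots,0)-\tfrac17(1,\dots,1),\qquad(\omega,\omega)=-\tfrac27,$$
and $g$ acts trivially on it.

Let $I$ be the lattice with basis $v,v'$ and Gram matrix $\left(\begin{smallmatrix}2N&B\\B&2C\end{smallmatrix}\right)$. There is only one class of positive binary forms of discriminant $-7$, so $I\cong\left(\begin{smallmatrix}2&1\\1&4\end{smallmatrix}\right)$. Hence $I^\vee/I$ is generated by a vector $\omega'$ of square $2/7$.

Adjoining $\omega'+\omega$ to $I\oplus S$ gives an even unimodular lattice of signature $(4,4)$, which is $U^4$. The isometry $g$ extends to it by the identity on $I$. Put $\Lambda=v^\perp\subset U^4$.

The vector $h=(Bv-2Nv')/7\in I$ is orthogonal to $v$ and has square $2m$. Both $\Lambda$ and $\mathbb Zh\oplus S$ have discriminant $14m$, so
$$\Lambda=\mathbb Zh\oplus S.$$
Since $g$ extends to $U^4$ fixing $v$, it acts trivially on the discriminant group of $\Lambda$. Since it has odd order, it has determinant 1 and preserves the orientation of positive 3-planes.

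A $\zeta$-eigenvector $\sigma\in S_{\mathbb C}$ satisfies $(\sigma,\sigma)=0$ and $(\sigma,\bar\sigma)>0$. By (K1) and (F2), it is the period of a marked manifold $X$ of type $\mathrm{Kum}_n$.

An integral class orthogonal to $\sigma$ is orthogonal to all Galois conjugates of this eigenline, hence to $S$. So $\operatorname{NS}(X)=\mathbb Zh$. Thus $X$ is projective and one of $\pm h$ is ample. By (K2) and (F2), $g=f^*$ for some $f\in\operatorname{Aut}(X)$.

*We may choose $f$ of order 7.* Let $G'=\langle\operatorname{Aut}_0(X),f\rangle$, and write $\Gamma=\Gamma_7\times\Gamma'$ with $|\Gamma'|=m^4$. The group $G'/\Gamma'$ has the normal subgroup $\Gamma_7\rtimes\langle\iota\rangle$ of index 7, in which $\langle\iota\rangle$ is a self-normalizing Sylow 2-subgroup. By the Frattini argument, the normalizer of $\langle\iota\rangle$ in $G'/\Gamma'$ has order 14 and surjects onto $\langle g\rangle$. Its preimage in $G'$ has order $14m^4$. A Sylow 7-subgroup of this preimage maps isomorphically onto $\langle g\rangle$.

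Fix such an $f$. We apply §3 to $\Gamma_7\rtimes\langle f\rangle$, where $\Gamma_7\cong\mathbb F_7^4$. Identifying the seventh roots of unity with $\mathbb F_7$, we regard $c_\lambda$ as a linear form on $\bigwedge^2\Gamma_7$.

### 4.2. The commutator pairing

The following computation is essentially contained in [OG].

**Lemma 4.1.** *The map $c:\Lambda/7\Lambda\to(\bigwedge^2\Gamma_7)^\vee$ is surjective.*

*Proof.* By (K3) and Lemma 3.1(2), we may work on $K_n(A)$. Let $A_0=\ker(A^N\to A)$ and $K'=A_0/\mathfrak S_N$. We have $A[N]$-equivariant maps
$$K_n(A)\to K'\leftarrow A_0,$$
where $A[N]$ acts on $A_0$ by diagonal translations.

A class $\ell\in H^2(A,\mathbb Z)$ induces a class $\mu(\ell)$ on $K_n(A)$. Suppose first that $\ell=c_1(L)$. Then $L^{\boxtimes N}$ descends to a line bundle on $K'$ whose pullback to $K_n(A)$ has class $\mu(\ell)$. This bundle is preserved by $A[N]$, since $\operatorname{Pic}K'$ injects into $\operatorname{Pic}K_n(A)$. Commutators of lifts are scalars, so they can be computed on $A_0$. By (3.1),
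$$c_{\mu(\ell)}(a/7,\,b/7)=\pm m\,\ell(a,b)\bmod7\qquad\text{for }a,b\in H_1(A,\mathbb Z).$$

Every class of positive square becomes algebraic after deforming $A$, and such classes generate $H^2(A,\mathbb Z)$. So the formula holds for all $\ell$. Since $7\nmid m$, the lemma follows. ∎

### 4.3. Some lift acts freely

Conjugation by $f$ is a unipotent operator $\rho$ on $\mathbb F_7^4$. In particular,
$$\sum_{i=0}^6\rho^i=(\rho-1)^6=0.$$
Write $\rho=\exp\nu$ with $\nu^4=0$. On $\bigwedge^2\Gamma_7$ put $D(x\wedge y)=\nu x\wedge y+x\wedge\nu y$. Then $\bigwedge^2\rho=\sum_{k\le6}D^k/k!$. So $\bigwedge^2\rho-1$ is $D$ times an invertible operator commuting with $D$.

*Step 1: $\nu^3\ne0$.* We have $S/7S\cong\mathbb F_7[g]/(g-1)^6$, so $(g-1)^4$ has rank 2 on $\Lambda/7\Lambda$. The map $c$ is equivariant, and by Lemma 4.1 its kernel is a line. Therefore $D^4\ne0$.

If $\nu^3$ were zero, then $\nu^2$ would have rank at most 1. This would give $D^4(x\wedge y)=6\,\nu^2x\wedge\nu^2y=0$, a contradiction.

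Choose $e\in\Gamma_7$ with $\nu^3e\neq0$, and put $w=\nu^2e\wedge\nu^3e\ne0$.

*Step 2: $c_\lambda(w)\ne0$ for some $\lambda\in S$.* We have $D^4(e\wedge\nu e)=(6-4)w$, so $w$ lies in the image of $\bigwedge^2\rho-1$. The form $c_h$ is $\rho$-invariant, so $c_h(w)=0$. The claim now follows from Lemma 4.1 and $\Lambda=\mathbb Zh\oplus S$.

*Step 3: the polarization.* Expanding $\rho^i=\exp(i\nu)$ gives
$$\sum_{0\le i<j\le6}\rho^ie\wedge\rho^je=\sum_{a,b=0}^3\frac{s_{ab}}{a!\,b!}\,\nu^ae\wedge\nu^be,\qquad s_{ab}=\sum_{0\le i<j\le6}i^aj^b.$$
For $a\le3$, the sum $\sum_{i<j}i^a$ is a polynomial in $j$ with denominators prime to 7 and leading term $j^{a+1}/(a+1)$. In $\mathbb F_7$, the sum $\sum_jj^k$ is $0$ for $0\le k\le5$ and $-1$ for $k=6$. Hence $s_{ab}=0$ for $a+b\le4$, while $s_{23}=-1/3$ and $s_{32}=-1/4$. The term with $a=b=3$ vanishes. Thus
$$\sum_{0\le i<j\le6}\rho^ie\wedge\rho^je=\tfrac1{12}\left(-\tfrac13+\tfrac14\right)w=5w.$$

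Take $\lambda$ as in Step 2. It satisfies (3.2) because it lies in $S$. By Step 3, the right side of (3.3) is nontrivial for $x=y=e$. By Proposition 3.3 and Lemma 3.2, some automorphism $zf$ of order 7 has no fixed point. Since 7 is prime, $X/\langle zf\rangle$ is an Enriques manifold of index 7.

This proves existence in Theorem A(2).

## 5. Completion of the proof of Theorem A

### 5.1. Existence for $d=2,3,4$

We recall the construction of [OS1, BNS]. Let $d\mid N$ and $A=E\times F$, where $F$ is an elliptic curve with an automorphism $\xi$ of order $d$. Choose $t\in E$ of order $d$. Choose $x_0\in F$ such that $Nx_0$ is a nonzero fixed point of $\xi$. The map
$$(e,x)\mapsto(e+t,\ x_0+\xi(x-x_0))$$
generates a free action of $\mathbb Z/d$ on $A$. Its translation part is $N$-torsion, so it acts on $K_n(A)$.

A subscheme of length $N$ invariant under a nontrivial subgroup has $F$-coordinates summing to $Nx_0\ne0$. So the action on $K_n(A)$ is free.

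### 5.2. Three restrictions

Let $f$ generate a free action of order $d\ge2$ on $X$ of type $\mathrm{Kum}_n$. Let $b$ be the rank of the invariant lattice in $H^2(X,\mathbb Z)$. There is an invariant Kähler class, so $b\geq1$.

**Lemma 5.1.** *The order $d$ is not $2p$ for an odd prime $p$.*

*Proof.* Suppose $d=2p$, and put $\tau=f^p$. By (F1) we can write $N=p^kN'$ with $N'$ even and prime to $p$. Every simple $\mathbb F_p[\mathbb Z/2p]$-module is one-dimensional, so $\Gamma_p$ has an $f$-invariant subgroup $H$ of order $p^k$.

We first describe the fixed locus of $H$ on $K_n(A)$. Put $A'=A/H$, and let $\psi:A'\to A$ be induced by multiplication by $p^k$. The $H$-invariant subschemes of length $N$ are the preimages of the subschemes $Z'\subset A'$ of length $N'$. Since $|H|$ is odd, the preimage of $Z'$ has sum $\psi(\sum Z')$.

The fixed locus is therefore the union of the fibres of $A'^{[N']}\to A'$ over $\ker\psi=\Gamma_p/H$. These are $p^{3k}$ hyperkähler manifolds of dimension $2N'-2$. Translation by $x\in\Gamma_p$ changes $\sum Z'$ by the image of $N'x$. So $\Gamma_p$ permutes the components transitively, with stabilizer $H$.

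Fixed loci of finite groups form smooth proper families under equivariant deformation. By (K3), the same description holds for $X^H$. The form $\sigma$ restricts to a symplectic form on each component.

The number of components is odd, so $\tau$ preserves one of them, say $Z$. Its stabilizer $G_Z$ in $\Gamma_p\rtimes\langle f\rangle$ is an extension of $\langle f\rangle$ by $H$. Apply the Frattini argument to the Sylow 2-subgroup $\langle\tau\rangle$ of the normal subgroup $H\langle\tau\rangle$. It shows that the centralizer of $\tau$ in $G_Z$ surjects onto $\langle f\rangle$. Hence some $\phi\in G_Z$ of $p$-power order commutes with $\tau$ and has multiplier of order $p$.

The multiplier $\xi$ of $\phi\tau$ has order $2p$. Since $p\nmid N'$, the holomorphic Lefschetz number of $\phi\tau$ on $Z$ is
$$\sum_{i=0}^{N'-1}\xi^{-i}\ne0.$$
So $\phi\tau$ has a fixed point. But $\tau$ is a power of $\phi\tau$, contradicting freeness. ∎

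**Lemma 5.2.** *If $d\in\{5,8\}$, then $b=1$.*

*Proof.* We first compute the numbers $h^{1,q}(X)$. Put
$$E(Z)=\sum(-1)^{p+q}h^{p,q}(Z)x^py^q,\qquad s=(1-y)^2,\qquad[k]=\sum_{i=0}^{k-1}y^{2i}.$$
Modulo $x^2$, only the partitions $(1^N)$ and $(2,1^{N-2})$ contribute to the Göttsche–Soergel formula [GS]. It reads
$$E(A)E(X)\equiv E(\operatorname{Sym}^NA)+xy\,E(A)\,E(\operatorname{Sym}^{N-2}A).$$
Also $E(A)\equiv(1-2x)s$, and Macdonald's formula gives $E(\operatorname{Sym}^kA)\equiv s[k]-2xs^2[k-1]$ for $k\ge2$. So the coefficient of $x$ in $E(X)$ is
$$2[N]-2s[N-1]+ys[N-2]=5y[N-1]-4y^2[N-2]+y^3[N-3].$$

Multiplication by $\bar\sigma^{\,n-q}$ is an isomorphism $H^{1,q}\to H^{1,2n-q}$ for $q\le n$ [Fu]. The corresponding Lefschetz decomposition is therefore
$$H^{1,*}(X)=\bigoplus_{q=1}^3\ \bigoplus_{i=0}^{N-q-1}\bar\sigma^{\,i}P_q.$$
Here $P_1=H^{1,1}$, $P_2=H^{1,2}$ and $P_3\subset H^{1,3}$ are representations of $\langle f\rangle$ of dimensions $5$, $4$ and $1$.

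Let $\eta$ be the character of $\langle f\rangle$ on $H^{2,0}$. At a nontrivial group element we have $\eta\neq1$ and $\eta^N=1$, so
$$\sum_{i=0}^{N-q-1}\eta^{-i}=-(\eta+\dots+\eta^q).$$
By freeness, the holomorphic Lefschetz number of $\Omega^1_X$ vanishes at such an element. This gives the identity of characters
$$P_1+(1+\eta+\eta^2)P_3=(1+\eta)P_2\tag{5.1}$$
at all nontrivial elements. It also holds at the identity, since $5+3=8$. Thus (5.1) is an equality of representations.

On the right of (5.1), the multiplicity of the trivial character is at most the sum of the multiplicities of $\eta$ and $\eta^{-1}$.

The cyclotomic polynomial $\Phi_d$ has degree 4 and $b_2(X)=7$. So each of $\eta^{\pm1}$ occurs exactly once in $H^2$, and neither occurs in $P_1$. Let $k_i\in\{0,1\}$ be the multiplicity of $\eta^i$ in $(1+\eta+\eta^2)P_3$. We obtain
$$b+k_0\le k_1+k_{-1}.$$
Since $d\ge5$, three consecutive residues modulo $d$ that include both $1$ and $-1$ also include $0$. Hence $b\le1$. ∎

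**Lemma 5.3.** *Suppose that $b=1$ and $\det(f^*|H^2)=1$. Write the characteristic polynomial of $f^*$ on $H^2$ as $(t-1)Q(t)$. Then there are integers $B,C$ such that $4NC-B^2$ is a positive divisor of $Q(1)$.*

*Proof.* By (K2), $f^*$ acts trivially on the discriminant group. By (K1), it extends to an isometry $g$ of $U^4$ fixing $v$. The invariant lattice $I$ of $g$ is even and positive definite of rank 2, and it contains $v$ as a primitive vector. Its determinant is therefore of the form $4NC-B^2>0$.

Put $S=I^\perp$. Since $U^4$ is unimodular, $S^\vee/S\cong I^\vee/I$ equivariantly. Hence $(1-g)S^\vee\subset S$. So $\det I=[S^\vee:S]$ divides $\det(1-g\,|\,S)=Q(1)$. ∎

### 5.3. Conclusion

By (F1), $d\mid N$ and $\Phi_d$ divides the characteristic polynomial of $f^*$ on $H^2$, which has degree 7. Hence
$$d\in\{2,3,4,5,6,7,8,9,10,12,14,18\}.$$
Subgroups of $\langle f\rangle$ also act freely, so Lemma 5.1 excludes $6,10,12,14$ and $18$. It remains to examine $d=5,8,9,7$.

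* If $d=5$, the characteristic polynomial is $\Phi_5\Phi_1^3$. This contradicts Lemma 5.2.
* If $d=8$, Lemma 5.2 shows that it is $\Phi_8\Phi_4\Phi_1$ or $\Phi_8\Phi_2^2\Phi_1$. By Lemma 5.3, $4NC-B^2\in\{1,2,4,8\}$. But $32\mid4N$, and none of $-1,-2,-4,-8$ is a square modulo 32.
* If $d=9$, it is $\Phi_9\Phi_1$. By Lemma 5.3, $4NC-B^2\in\{1,3\}$. But $36\mid4N$, and neither $-1$ nor $-3$ is a square modulo 36.
* If $d=7$, it is $\Phi_7\Phi_1$. By Lemma 5.3, $4NC-B^2\in\{1,7\}$. The value 1 is impossible modulo 4, so (4.1) holds.

In the last case, $Y=X/\langle f\rangle$ has $b_2(Y)=1$. Contraction with $\sigma$ identifies $H^1(Y,T_Y)$ with the eigenspace of $f^*$ on $H^{1,1}(X)$ whose eigenvalue is the multiplier of $f$. That eigenvalue is simple on $H^2(X,\mathbb C)$, so $H^1(Y,T_Y)=0$. Theorem A is proved. ∎

## 6. O'Grady's sixfolds

By (F1), the index of an Enriques sixfold divides 4. So Theorem B follows once we find a free action of $\mathbb Z/4$ on a manifold of type OG6. We start from a natural automorphism, contract and smooth equivariantly, and then apply Proposition 3.3.

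### 6.1. The abelian surface

Let $F=\mathbb C/\mathbb Z[i]$, and let $E$ be an elliptic curve not isogenous to $F$. Choose a primitive $e\in H_1(E,\mathbb Z)$, and put $u=(e/2,(1+i)/2)$. Let $A$ be the quotient of $E\times F$ by the 2-torsion point $u$. Then
$$H_1(A,\mathbb Z)=\big(H_1(E,\mathbb Z)\oplus\mathbb Z[i]\big)+\mathbb Zu.$$

The automorphism $(1,i)$ descends to an automorphism $\phi$ of $A$ of order 4. The operator $1+\phi+\phi^2+\phi^3$ is $4$ on $H_1(E,\mathbb Z)$, is zero on $\mathbb Z[i]$, and sends $u$ to $(2e,0)$. On the other hand, $(1-\phi^2)u=(0,1+i)\notin2H_1(A,\mathbb Z)$. Hence
$$1+\phi+\phi^2+\phi^3=0\quad\text{and}\quad1+\phi^2\ne0\qquad\text{on }A[2].\tag{6.1}$$

The images of $E$ and $F$ meet in two points and span $\operatorname{NS}(A)_{\mathbb Q}$. Classes of elliptic curves in $A$ are primitive, and $(E+F)/2$ has odd square. Therefore $\operatorname{NS}(A)=\mathbb ZE\oplus\mathbb ZF\cong U(2)$. The map $\phi^*$ is the identity on $\operatorname{NS}(A)$, and its square is $-1$ on the orthogonal complement.

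### 6.2. The moduli space and its commutator pairing

Let $v=(2,0,-2)$ and let $H$ be a $v$-generic polarization. Let $K$ be the moduli space of $H$-semistable sheaves on $A$ with Mukai vector $v$ such that both the sheaf and its Fourier–Mukai transform have trivial determinant.

By [LS, PR1, PR2], the blow-up $X_0$ of $K$ along its reduced singular locus is of type OG6, and there is an orthogonal decomposition of Hodge structures
$$\Lambda:=H^2(X_0,\mathbb Z)=v^\perp\oplus\mathbb Z\varepsilon=H^2(A,\mathbb Z)\oplus\mathbb Z\alpha\oplus\mathbb Z\varepsilon.$$
Here $\alpha=(1,0,1)$, the exceptional divisor has class $2\varepsilon$, and $\alpha^2=\varepsilon^2=-2$.

The group $\Gamma=A[2]\times\hat A[2]$ acts on $K$ and $X_0$ by translation and tensor product. It acts trivially on $\Lambda$ [MW]. The map $\phi$ fixes the class of $H$, so $G=\Gamma\rtimes\langle\phi\rangle$ acts on $X_0$. On $\Lambda$, the map $\phi$ acts naturally on $H^2(A,\mathbb Z)$ and fixes $\alpha$ and $\varepsilon$.

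**Lemma 6.1** (compare [OG]). *For $x\in A[2]$ and $y\in\hat A[2]$, the value $c_\alpha(x,y)$ is the Weil pairing $\langle x,y\rangle\in\{\pm1\}$.*

*Proof.* Up to sign, $\alpha$ is the class of the pullback of the determinant line bundle on $K$ attached to $\kappa=[\mathcal O_A]+[\mathcal O_0]$ [HL, §8.1]. Consider the map
$$A\times\hat A\to K,\qquad(a,L)\mapsto(I_a\otimes L)\oplus(I_{-a}\otimes L^{-1}).$$
It is $\Gamma$-equivariant, where $\Gamma$ acts on the source by translation. As in Lemma 4.1, we may compute the commutator after pulling back along this map.

Let $\mathcal P$ be the Poincaré bundle. The family $I_a\otimes L$ has class $[\mathcal P]-[\mathcal P\otimes\mathcal O_\Delta]$. Multiplying by $\kappa$ and pushing forward to $A\times\hat A$ gives
$$[\mathcal O_{A\times0}]+[\mathcal O]-[\mathcal P]-[\mathcal O_{0\times\hat A}].$$
Its determinant is $\mathcal P^{-1}$. The second summand of the family contributes $(-1)^*\mathcal P^{-1}\cong\mathcal P^{-1}$. So the pullback is $\mathcal P^{-2}$, and (3.1) gives the Weil pairing. ∎

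### 6.3. Equivariant smoothing

The class $\alpha$ is $\phi$-invariant on $X_0$, so it does not satisfy (3.2). The next proposition changes this.

**Proposition 6.2.** *There is a small deformation $X$ of $X_0$ with an action of $G$ such that:*

1. *the action of $\Gamma$ is the deformation of its action on $X_0$;*
2. *the automorphism $f$ by which $\phi$ acts satisfies $(f^*)^2\alpha=-\alpha$.*

The proof uses two published results. The *divisibility* of a class $\delta$ is the positive generator of $(\delta,\Lambda)$.

**(O1)** [MR, Theorem 1.2]. On a manifold of type OG6, the closure of the birational Kähler cone is the closure of a chamber of the positive cone. The walls are orthogonal to the integral $(1,1)$-classes of divisibility 2 and square $-2$ or $-4$. The Kähler cone is a chamber for the larger set of walls obtained by allowing also all integral $(1,1)$-classes of square $-2$.

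**(O2)** ([Na, Theorem 2.2], [M3]). Let $\pi:X_0\to Y$ be a birational morphism from a projective hyperkähler manifold onto a normal projective variety. Then $\pi$ extends naturally to a fibrewise bimeromorphic morphism $\Pi:\mathcal X\to\mathcal Y$ of Kuranishi families, over a finite map $q:\operatorname{Def}(X_0)\to\operatorname{Def}(Y)$. The map $q$ is the quotient by the Weyl group $W$ generated by the reflections in the classes of the $\pi$-exceptional prime divisors. Here $W$ acts on $\operatorname{Def}(X_0)$ through the local period map.

*Proof of Proposition 6.2.*

*Step 1: the contraction.* With the appropriate sign, the Donaldson class $\ell=\pm(0,H,0)\in\Lambda$ is nef [HL, §§8.1–8.2]. It has positive square, so it is big. By the base point free theorem, a multiple of $\ell$ defines a birational morphism $\pi:X_0\to Y$ onto a normal projective variety. This morphism is $G$-equivariant.

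The classes $\varepsilon$ and $\alpha-\varepsilon$ have divisibility 2 and squares $-2$ and $-4$, and they are orthogonal to $\ell$. We claim that their reflections lie in $W$.

Consider the reflection group generated by the first set of walls in (O1). The class $\ell$ lies in the closed birational Kähler chamber. So its stabilizer is generated by the reflections in those facets of this chamber that contain $\ell$. Each facet is orthogonal to a prime exceptional divisor $D$ [M1, §§5–6]. If $(D,\ell)=0$, then $D\cdot\ell^5=0$ by the Fujiki relation, so $\pi$ contracts $D$. This proves the claim.

The product $r\in W$ of the two reflections is a rotation of order 4 on $\mathbb Z\alpha\oplus\mathbb Z\varepsilon$, and is the identity on $H^2(A,\mathbb Z)$.

*Step 2: a fixed period.* Put $g=r\phi^*$. It is the identity on $\operatorname{NS}(A)$, and $g^2=-1$ on the rank 6 lattice $\Lambda^-=\operatorname{NS}(A)^\perp\subset\Lambda$. The period $\sigma_0$ of $X_0$ is an eigenvector of both $g$ and $\phi^*$, with eigenvalue $\xi\in\{\pm i\}$.

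The $\xi$-eigenspace $V$ of $g$ is isotropic, and $V\oplus\bar V=\Lambda^-_{\mathbb C}$. So a neighbourhood of $[\sigma_0]$ in $\mathbb P(V)$ lies in $\operatorname{Def}(X_0)$. Take a very general point $t$ of this neighbourhood, and put $X=\mathcal X_t$. Then $\operatorname{NS}(X)=\operatorname{NS}(A)$. In particular $X$ is projective, and its transcendental lattice is $\Lambda^-$.

*Step 3: the action on $X$.* The variety $Y$ is not uniruled and has irregularity zero, so it has no nonzero vector fields. Its Kuranishi family is therefore universal, as is that of $X_0$. After shrinking the bases, $G$ acts on both families, and $\Pi$ and $q$ are equivariant.

The group $\Gamma$ fixes $t$. Also $\phi^*t=r^{-1}t$ and $r\in W$, so $\phi$ fixes $q(t)$. Thus $G$ acts on the fibre $\mathcal Y_{q(t)}$.

The lattice $\operatorname{NS}(X)\cong U(2)$ has no class of square $-2$. Its classes of square $-4$ are primitive in the unimodular lattice $H^2(A,\mathbb Z)$, so they have divisibility 1. By (O1), the Kähler cone of $X$ is its whole positive cone. Hence $\ell$ has nonzero degree on every curve in $X$.

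For a sufficiently small base we have $H^2(\mathcal Y,\mathbb Q)\cong H^2(Y,\mathbb Q)$, so $\ell$ is pulled back from a rational class on $\mathcal Y$. Therefore $\Pi_t:X\to\mathcal Y_{q(t)}$ contracts no curve. It is a finite bimeromorphic map onto a normal space, hence an isomorphism. We transport the action of $G$ to $X$. Assertion 1 follows from the equivariance of $\Pi$.

*Step 4: the action on $\alpha$.* The map
$$H^2(Y,\mathbb C)\cong H^2(\mathcal Y,\mathbb C)\to H^2(X,\mathbb C)$$
is $G$-equivariant, and under the marking it equals $\pi^*$. Since $Y$ has rational singularities, $\pi^*$ is injective and its image contains $\sigma_0$. So $f^*$ has the eigenvalue $\xi=\pm i$.

On the rank 2 lattice $\operatorname{NS}(X)$, the map $f^*$ fixes an ample class, so its square is the identity there. If $f^2$ were symplectic, it would also act trivially on the transcendental lattice. That contradicts the existence of the eigenvalue $\xi$.

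Since $f^4=1$, the multiplier of $f^2$ is therefore $-1$. So $(f^*)^2=-1$ on the transcendental lattice $\Lambda^-$, which contains $\alpha$. ∎

### 6.4. Proof of Theorem B

Apply Proposition 3.3 to the manifold $X$ of Proposition 6.2, with $d=4$ and $\lambda=\alpha$. Condition (3.2) holds because $(f^*)^2\alpha=-\alpha$.

The operator $\rho$ is $\phi$ on $A[2]$ and its contragredient on $\hat A[2]$. It preserves the Weil pairing, and $\sum_{i=0}^3\rho^i=0$ by (6.1). By Lemmas 3.1(2) and 6.1, for $x\in A[2]$ and $y\in\hat A[2]$ we have
$$\prod_{0\le i<j\le3}c_\alpha(\rho^ix,\rho^jy)=\big\langle(3\phi^{-1}+2\phi^{-2}+\phi^{-3})x,\ y\big\rangle=\big\langle\phi(1+\phi^2)x,\ y\big\rangle.$$
By (6.1) and the nondegeneracy of the Weil pairing, this equals $-1$ for some $x,y$.

So there is $z\in\Gamma$ with $(zf)^4=1$ and $o_{\alpha,4}(zf)\neq1$. Put $\tau=(zf)^2$. Then $\tau^*\alpha=-\alpha$. The square of a lift of $zf$ is a lift of $\tau$, so
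$$o_{\alpha,2}(\tau)=o_{\alpha,4}(zf)\neq1.$$
By Lemma 3.2, $\tau$ has no fixed point. Hence $\langle zf\rangle\cong\mathbb Z/4$ acts freely. The quotients $X/\langle zf\rangle$ and $X/\langle\tau\rangle$ are Enriques manifolds of indices 4 and 2. ∎
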